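\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\by}{\boldsymbol y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\sT}{\mathsf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ul}{\mathrm{uloc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

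\title[Expanding vortex spirals]{Construction of expanding multi-vortex solutions for the Gross--Pitaevskii equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the planar Gross--Pitaevskii equation has solutions in which several vortices spiral away from each other forever. Take any solution of the Kirchhoff point vortex system, with degrees $\pm1$, whose mutual distances are asymptotic to positive multiples of $t^{1/2}$. We construct a global solution which converges as $t\to\infty$ to the product of the Ginzburg--Landau vortices centered at these points. No stability or nondegeneracy of the motion is assumed, and such motions already occur with four vortices. Earlier derivations of the Kirchhoff law for non-rigid motions hold on bounded time intervals.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
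The Gross--Pitaevskii equation in the plane is
\begin{equation}\label{GP}
i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad t\in\R,\ x\in\R^2\simeq\mathbb C.
\end{equation}
It has the Hamiltonian form $i\partial_t\psi=E'(\psi)$, where
\[
E(\psi)=\int e(\psi),\qquad e(\psi)=\tfrac12|\nabla\psi|^2+\tfrac14(1-|\psi|^2)^2 .
\]
Fields with nonzero degree at infinity have infinite energy. For such fields we use the global Cauchy theory of Bethuel and Smets \cite{BS}, recalled in Appendix~\ref{app}.

The degree one vortex is the smooth stationary solution $W(x)=U(|x|)x/|x|$, where
\[
U''+s^{-1}U'-s^{-2}U+(1-U^2)U=0,\qquad U(0)=0,\quad U(\infty)=1 .
\]
It satisfies $U'(0)>0$, $0<U(s)<1$ for $s>0$, and $|\nabla^k(1-|W|^2)|\lesssim(1+|x|)^{-2-k}$; see \cite{HH,GPS}. Given degrees $d_1,\dots,d_n\in\{\pm1\}$ and distinct points $\ba=(a_1,\dots,a_n)$, set
\[
W_{\ba}(x)=\prod_{d_j=1}W(x-a_j)\prod_{d_j=-1}\overline W(x-a_j).
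\]
Formally \cite{Neu}, distant vortices move according to the Kirchhoff law
\begin{equation}\label{K}
\dot z_j=X_j(\bz):=2\sum_{k\ne j}d_k\frac{(z_j-z_k)^\perp}{|z_j-z_k|^2}.
\end{equation}
The relation between \eqref{GP} and \eqref{K} leads to two problems.
\begin{enumerate}
\item[(i)] To justify \eqref{K} on a given time interval, as the ratio $\varepsilon$ of the core size to the distance between the vortices tends to $0$.
\item[(ii)] To describe the motion of the vortices of a fixed solution as $t\to\infty$.
\end{enumerate}

Problem (i) was solved on bounded domains in \cite{CJ,LX} and on the plane in \cite{BJS}. The quantitative results of Jerrard and Spirn \cite{JS1,JS2} reach times of order $|\log\varepsilon|$ on the scale of the vortex motion. Del Pino, Juneman and Musso \cite{DJM} construct solutions with sharp asymptotics on any fixed finite interval.

Much less is known about (ii). Gravejat, Pacherie and Smets \cite{GPS} prove that a single vortex is orbitally stable, and they raise the question of following several vortices on longer time scales. The multi-vortex solutions that have been described for all time move rigidly: they are travelling waves \cite{BeSa,CP,LW} or, in a disc, rotating waves \cite{Ve}. The obstacle is that accelerated vortices emit sound, which acts back on them. For a rotating pair, Ovchinnikov and Sigal \cite{OS} predict that this effect eventually destroys the Kirchhoff motion.

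We solve (ii) for the expanding motions of \eqref{K}, for which the law turns out to be asymptotically exact. The distance to a multi-vortex is measured, in the spirit of \cite{GPS}, by
\[
\dist(\psi,W_{\ba})=\|\psi-W_{\ba}\|_{H^1_\ul}+\big\|\nabla\big((\psi-W_{\ba})\overline{W_{\ba}}\big)\big\|_{L^2(\R^2)}+\big\||\psi|^2-|W_{\ba}|^2\big\|_{L^2(\R^2)},
\]
where $\|f\|_{H^1_\ul}=\sup_{x_0}\|f\|_{H^1(B(x_0,1))}$.

\begin{theorem}\label{main}
Let $n\ge2$ and $d_1,\dots,d_n\in\{\pm1\}$. Let $\bz$ be a solution of \eqref{K}, defined for large $t$, such that
\begin{equation}\label{hyp}
\lim_{t\to\infty}t^{-1/2}|z_j(t)-z_k(t)|\in(0,\infty)\quad\text{for all }j\ne k.
\end{equation}
For any $\delta>0$, there is a global solution $\psi$ of \eqref{GP} such that, for large $t$,
\begin{equation}\label{concl}
\dist\big(\psi(t),W_{\bz(t)}\big)\lesssim t^{-1/2+\delta}.
\end{equation}
Moreover, there is a Lipschitz curve $\ba(t)$ such that
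\[
|\ba(t)-\bz(t)|\lesssim t^{-1/2+\delta},\qquad\|\psi(t)-W_{\ba(t)}\|_{H^1_\ul}\lesssim t^{-1}\log^4t .
\]
\end{theorem}

Condition \eqref{hyp} holds for every self-similar spiral $\bz(t)=t^{1/2+i\omega}\bc$. It forces $n=(\sum d_j)^2$, and in Lemma~\ref{four} we exhibit a one-parameter family of spirals with degrees $(1,1,1,-1)$. Thus \eqref{GP} has solutions of degree two which split into four vortices, receding like $t^{1/2}$, with no radiation left at $t=\infty$. To our knowledge, these are the first solutions of \eqref{GP} for which a non-rigid vortex motion is described up to infinite time. We do not discuss their stability, and the rotating pair of \cite{OS} is not covered by \eqref{hyp}.

\begin{remark}
For a self-similar spiral, $\psi(\varepsilon^{-2}t,\varepsilon^{-1-2i\omega}x)$ solves the equation with core size $\varepsilon$. For small $\varepsilon$, its vortex centers lie within $C\varepsilon^{2-2\delta}t^{-1/2+\delta}$ of $\bz(t)$ on the whole half-line $t\ge1$. The error obtained in \cite{DJM} on finite intervals is $O(\varepsilon^2|\log\varepsilon|^2)$.
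\end{remark}

For the incompressible Euler equation, solutions following a spiral of three vortices were obtained by Zbarsky \cite{Zb} and by D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP}. There is no sound in that setting, and the proofs rely on the transport of vorticity.

Our proof uses uniform estimates backward in time and compactness, as in \cite{Me,Ma}, with the topological argument of \cite{CMM} for the unstable directions. The energy is corrected by a virial term, an idea of Rapha\"el and Szeftel \cite{RS}. Jendrej and Martel \cite{JM} combine these tools to follow self-similar solutions of a reduced system of interacting bubbles, and we use the same scheme, including a slowly varying cut-off of the virial field. An energy modified by a localized momentum and mass appears for \eqref{GP} in \cite{DJM}. The use of localized momenta to locate the vortices goes back to \cite{CJ,LX}.

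\subsection{Notation}
We write $x^\perp=ix$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\jr=1+r$, $\la f,g\ra=\re(f\bar g)$ and $(f,g)=\int\la f,g\ra$. The current and the stress are
\[
J(\psi)=\im(\bar\psi\nabla\psi),\qquad\sT(\psi)=\re(\nabla\psi\otimes\nabla\bar\psi).
\]
Solutions of \eqref{GP} satisfy
\begin{equation}\label{laws}
\partial_t|\psi|^2=-2\dv J(\psi),\qquad\partial_tJ(\psi)=-2\dv\sT(\psi)-\tfrac12\nabla\big(|\psi|^4-\Delta|\psi|^2\big).
\end{equation}
The function $\chi$ is smooth and radial, with values in $[0,1]$, equal to $1$ on $B_1$ and supported in $B_2$. We set $m=\chi/\int\chi$ and $m_L=L^{-2}m(\cdot/L)$. The real and imaginary parts of $\zeta$ are denoted by $\zeta_1$ and $\zeta_2$.

\subsection{Finite dimensional dynamics}
The field $X$ is homogeneous of degree $-1$, commutes with rotations and satisfies $\sum d_jX_j=0$. In particular, $t^{1/2+i\omega}\bc$ solves \eqref{K} if and only if
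\begin{equation}\label{ss}
X(\bc)=(\tfrac12+i\omega)\bc .
\end{equation}

\begin{lemma}\label{ode}
Under \eqref{hyp}, we have $(\sum d_j)^2=n$. Moreover, there are a solution $(\bc,\omega)$ of \eqref{ss} with distinct $c_j$, and a smooth real function $\vartheta$, such that
\[
t^{-1/2}e^{-i\vartheta}\bz\to\bc,\qquad t\dot\vartheta\to\omega,\qquad t^2|\ddot\vartheta|+t^{1/2}|\dot\bz|+t^{3/2}|\ddot\bz|\lesssim1 .
\]
\end{lemma}
\begin{proof}
The conservation of $\sum_{j<k}d_jd_k\log|z_j-z_k|$ gives $\sum_{j<k}d_jd_k=0$, which is the first claim. Let $\vartheta=\arg(z_1-z_2)$ and $\boldsymbol u=t^{-1/2}e^{-i\vartheta}\bz$. Since $\sum d_jz_j$ is constant and $\sum d_j\neq0$, the curve $\boldsymbol u$ is bounded. Its limit points have prescribed mutual distances and satisfy $u_1-u_2>0$ and $\sum d_ju_j=0$. There are at most two such configurations, and the limit set is connected, so $\boldsymbol u$ converges to some $\bc$.

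Then $t\dot\vartheta=\im\frac{X_1(\boldsymbol u)-X_2(\boldsymbol u)}{u_1-u_2}$ has a limit $\omega$. Hence $t\dot{\boldsymbol u}=X(\boldsymbol u)-(\frac12+it\dot\vartheta)\boldsymbol u$ has a limit, which must be $0$. The remaining bounds follow by differentiating \eqref{K}.
\end{proof}

Families of self-similar configurations with the degrees of the next lemma were computed numerically by Gotoda \cite{Go}.

\begin{lemma}\label{four}
Let $(d_1,d_2,d_3,d_4)=(1,1,1,-1)$. For every large $\omega$, equation \eqref{ss} has a solution made of distinct points.
\end{lemma}
\begin{proof}
Let $g=\sum_{j<k}d_jd_k\log(c_j-c_k)$, defined locally, and $I=\sum_{j<k}d_jd_k|c_j-c_k|^2$. After a translation, $\sum d_jc_j=0$. Then $\overline{X_j}=-2id_j\partial_{c_j}g$ and $\partial_{c_j}I=2d_j\bar c_j$, so that $4\partial g=\lambda\partial I$ means $X(\bc)=i\bar\lambda\bc$. If $\im\lambda>0$, a dilation turns this into \eqref{ss} with $\omega=\re\lambda/(2\im\lambda)$.

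Use the complex coordinates $(c_4,s,x,y)$ given by $(c_j-c_4)_{j\le3}=s(2+2x,1+iy,1-iy)$. Up to an additive constant in $g$,
\[
g=\log\frac{yH}{(1+x)(1+y^2)},\qquad H=(1+2x)^2+y^2,\qquad I=4|s|^2(|x|^2+|y|^2-1).
\]
For $s=1$, the system $4\partial g=\lambda\partial I$ becomes
\begin{equation}\label{sys}
g_x=\lambda\bar x,\qquad g_y=\lambda\bar y,\qquad|x|^2+|y|^2=1 .
\end{equation}
Consider first real $x\in[-\frac12,-\frac13]$ and $y=\sqrt{1-x^2}$, so that $H=3x^2+4x+2\in[\frac34,1]$. The derivative of $g$ along this arc is
\[
\frac{6x+4}{3x^2+4x+2}+\frac{2x}{2-x^2}-\frac1{1-x^2}.
\]
Each of the three terms has a positive derivative. The sum equals $-\frac47$ at $x=-\frac12$ and $2-\frac6{17}-\frac98>0$ at $x=-\frac13$. So $g$ has a nondegenerate critical point on the arc, which is a real solution of \eqref{sys}. At this point, using $0\le1+2x\le\frac13$,
\begin{gather*}
\lambda=\frac1{y^2}+\frac2H-\frac2{1+y^2}>0,\qquad g_{xx}=\frac{8(y^2-(1+2x)^2)}{H^2}+\frac1{(1+x)^2}>0,\\
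g_{yy}+\lambda=\frac{4(1+2x)^2}{H^2}-\frac4{(1+y^2)^2}<0 .
\end{gather*}
Therefore $\det(\nabla^2g+\lambda\,\mathrm{Id})<0$.

Now linearize \eqref{sys} in the five real unknowns $(x,y,\re\lambda)$. The linearization splits into two blocks. The block acting on the real parts is invertible because the critical point is nondegenerate. The block acting on the imaginary parts is $\nabla^2g+\lambda\,\mathrm{Id}$. By the implicit function theorem, \eqref{sys} has a solution for every small $\im\lambda>0$, and $\omega\to\infty$ continuously as $\im\lambda\to0^+$.
\end{proof}

Let us explain the strategy. Along the motion the strain between the vortices is of size $1/t$, so the energy $\cH$ of a perturbation can only be expected to satisfy $\cH'\ge-Ct^{-1}\cH-(\text{source})$. The sound emitted by the vortices gives a source of size about $t^{-3}$. To integrate from $t=\infty$ we therefore need $C<2$. We obtain this by transporting the perturbation with a field that is almost conformal, which is possible because the motion is asymptotically self-similar. No description of the wave zone is then needed.

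Section~\ref{s2} contains a coercivity estimate for one vortex in a large disc. Theorem~\ref{main} is proved in Section~\ref{s3}.

\section{A coercivity result}\label{s2}
We use the following theorem.

\begin{lemma}[{\cite{DFK}}]\label{dfk}
Let $g\in H^1_{\rm loc}(\R^2)$ be such that $\nabla g$, $(1-U^2)^{1/2}g$ and $\la W,g\ra$ belong to $L^2$. Then
\[
\int|\nabla g|^2-(1-U^2)|g|^2+2\la W,g\ra^2\ge0,
\]
with equality if and only if $g=b\cdot\nabla W$ for some $b\in\R^2$.
\end{lemma}

For $g\in H^1(B_R)$, define
\[
Q_R(g)=\int_{B_R}\big(|\nabla g|^2-(1-U^2)|g|^2+2\la W,g\ra^2\big)-\frac{U'(R)}{U(R)}\int_{\partial B_R}|g|^2 .
\]
Let $\zeta=g/W$ and let $\phi$ be the polar angle. For $0<s<R$, an integration by parts gives
\begin{equation}\label{Qs}
Q_R(g)=Q_s(g)+\int_{s<|x|<R}\Big(U^2|\nabla\zeta|^2+2U^4\zeta_1^2+\frac{4U^2}{|x|^2}\zeta_1\partial_\phi\zeta_2\Big).
\end{equation}
Fix $r_0\geq2$ such that the integrand is at least $\frac12(|\nabla\zeta|^2+\zeta_1^2)$ for $|x|\ge r_0$, and set
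\[
\|g\|_{(R)}^2=\|g\|_{H^1(B_{r_0})}^2+\int_{r_0<|x|<R}\big(|\nabla\zeta|^2+\zeta_1^2\big).
\]
Any $g$ can be written as
\begin{equation}\label{dec}
g=b\cdot\nabla W+i\gamma W+g^\perp,\qquad b\in\R^2,\quad\gamma\in\R,\quad|b|+|\gamma|\lesssim\|g\|_{L^2(B_1)},
\end{equation}
with $g^\perp$ orthogonal in $L^2(B_1)$ to $\partial_1W$, $\partial_2W$ and $iW$.

\begin{lemma}\label{coer}
There are $c,C>0$ such that, for all large $R$ and all $g\in H^1(B_R)$,
\[
Q_R(g)\ge c\|g^\perp\|_{(R)}^2-CR^{-2}|b|^2 .
\]
\end{lemma}
\begin{proof}
We first treat the case $g=g^\perp$. If the claim fails, there are $R_k\to\infty$ and $g_k=g_k^\perp$ with $\|g_k\|_{(R_k)}=1$ and $Q_{R_k}(g_k)\le1/k$. Let $g$ be a weak limit in $H^1_{\rm loc}$ of a subsequence. The form $Q_{r_0}-\|\cdot\|^2_{H^1(B_{r_0})}$ is weakly continuous. Hence \eqref{Qs} with $s=r_0$ shows that $g\ne0$, $\|g\|_{(\infty)}\le1$ and $Q_\infty(g)\le0$, where $Q_\infty$ is defined by \eqref{Qs}.

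Write $g=W\zeta^0+W\zeta^1$, with $\zeta^0$ radial and $\zeta^1$ of zero mean on circles. By rotation invariance, $Q_\infty(g)=Q_\infty(W\zeta^0)+Q_\infty(W\zeta^1)$. The radial function $U\zeta^0$ tends to $0$ at the origin, since $W\zeta^0\in H^1_{\rm loc}$. Letting $s\to0$ in \eqref{Qs}, we get
\[
Q_\infty(W\zeta^0)=\int U^2|\nabla\zeta^0|^2+2U^4(\re\zeta^0)^2 .
\]
By the Wirtinger inequality, $\zeta^1/|x|\in L^2(|x|>1)$. So Lemma~\ref{dfk} applies to $W\zeta^1$, and the integral there equals $Q_\infty(W\zeta^1)$. It follows that $g$ is a combination of $iW$, $\partial_1W$ and $\partial_2W$, which contradicts $g=g^\perp\ne0$.

In general, $k=b\cdot\nabla W+i\gamma W$ solves the linearized equation, so that
\[
Q_R(k,f)=U(R)^2\int_{\partial B_R}\la\partial_{|x|}(k/W),f/W\ra .
\]
On $\partial B_R$, the function $\partial_{|x|}(k/W)$ has zero mean and is $O(R^{-2}|b|)$. By the trace and Poincar\'e inequalities, $|Q_R(k,f)|\lesssim R^{-1}|b|\,\|\nabla(f/W)\|_{L^2(R/2<|x|<R)}$. We conclude by taking $f=g^\perp$ and $f=k$.
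\end{proof}

\section{Construction of multi-vortex solutions}\label{s3}
Fix $\bz$ as in Theorem~\ref{main}, and $\bc,\omega,\vartheta$ as in Lemma~\ref{ode}. All times satisfy $t\ge T_0$, where $T_0$ is large. Implicit constants do not depend on $T_0$, nor on the final time $T$ introduced below. We set
\[
\ell=t^{1/2},\qquad N=t^{-1}\log^4t,\qquad R=\log^3t .
\]

\subsection{Refined approximate solution}
Let $\ba$ satisfy $|\ba-\bz(t)|<1$. We write $X=X(\ba)$, $\partial_X=X\cdot\partial_{\ba}$ and
\[
r_j=|x-a_j|,\quad r=\min_jr_j,\quad v_j=d_j\frac{(x-a_j)^\perp}{r_j^2},\quad v=\sum_jv_j,\quad\chi_0=\prod_j\big(1-\chi(x-a_j)\big).
\]
Note that $X_j=2(v-v_j)(a_j)$.

We first construct the transport field. Let $h$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a small $\tau>0$, set $\lambda_0(y)=h(\tau\log|y|)$, $\lambda_j(y)=h(3+\tau\log|y-c_j|)$ and
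\[
\bar V(y)=(\tfrac12+i\omega)\Big(\lambda_0(y)\,y-\sum_j\lambda_j(y)(y-c_j)\Big).
\]
The symmetric part of $\nabla\bar V$ is $\frac12(\lambda_0-\sum\lambda_j)\mathrm{Id}+O(\tau)$, and $0\le\lambda_0-\sum\lambda_j\le1$. Fix $\tau$ so that its eigenvalues lie in $[-\frac1{10},\frac6{10}]$. Then fix $\kappa>0$ so that the discs $B(c_j,3\kappa)$ are disjoint and $\bar V$ is constant on each of them.

For $e\in\R^2$, the field
\[
\xi_{j,e}=-\nabla^\perp\Big[\chi\Big(\frac{x-z_j}{\kappa\ell}\Big)\,e^\perp\cdot(x-z_j)\Big]
\]
is divergence free and equals $e$ on $B(z_j,\kappa\ell)$. Define
\begin{equation}\label{defV}
V=\ell^{-1}e^{i\vartheta}\bar V(\ell^{-1}e^{-i\vartheta}x)+\sum_j\xi_{j,e_j},\qquad q=\dv V,\qquad\mu=\sum_j(X_j-V)\cdot v_j,
\end{equation}
where $e_j=X_j-\ell^{-1}e^{i\vartheta}(\frac12+i\omega)c_j$. By Lemma~\ref{ode}, $e_j=o(\ell^{-1})$. Hence
\begin{equation}\label{conf}
V=X_j\ \text{ on }B(z_j,\kappa\ell),\qquad-\frac{|u|^2}{8t}\le u\cdot(\nabla V)u\le\frac{5|u|^2}{8t}\quad\text{for }u\in\R^2 .
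\end{equation}
The $2R$-neighborhoods of the supports of $\nabla V$ and $\nabla\xi_{j,e}$ lie in
\[
\Sigma=\{r\ge\kappa\ell/2,\ |x|\le C\ell\}.
\]
The function $\mu$ is smooth, and it decays like $|x|^{-2}$ because $\sum d_jX_j=0$. By homogeneity and Lemma~\ref{ode}, for $p\le2$,
\begin{equation}\label{symb}
|\nabla^k\partial_{\ba}^l\partial_t^pV|\lesssim\ell^{-1-k-l-2p},\qquad|\nabla^k\partial_{\ba}^l\partial_t^p\mu|\lesssim\ell^{-l-2p}(\ell+r)^{-2-k}.
\end{equation}

Next we correct the modulus of $W_{\ba}$ according to Bernoulli's law:
\[
\Psi=\Psi_{\ba}=(1+\eta)W_{\ba},\qquad\eta=\tfrac12\chi_0B,\qquad B=\sum_jX_j\cdot v_j-\sum_{j\ne k}v_j\cdot v_k .
\]
Let $A=|\Psi|$ and $\rho=A^2$, so that $\nabla\Psi/\Psi=\nabla\log A+iv$. Finally, for unit vectors $e$, set
\[
G=E'(\Psi)+iV\cdot\nabla\Psi-\mu\Psi,\qquad P_{j,e}(\psi)=\frac12\int\xi_{j,e}\cdot J(\psi).
\]

\begin{lemma}\label{prof}
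The following estimates hold.
\begin{enumerate}
\item[(i)] $|1-\rho|\lesssim\jr^{-2}$ and $|\nabla\Psi|+|\partial_{\ba}\Psi|\lesssim\jr^{-1}$. Moreover, $|\nabla^kA|\lesssim r^{-2-k}$ for $r\ge1$ and $k=1,2$, and $|\partial_{\ba}A|\lesssim\ell^{-3}$ on $\Sigma$.
\item[(ii)] $|G|\lesssim(\ell+r)^{-2}\jr^{-2}$. Moreover, $i\partial_X\Psi-E'(\Psi)=-G+i\alpha\Psi$, where $\alpha$ is real and $|\alpha|\lesssim\ell^{-2}(\ell+r)^{-2}$.
\item[(iii)] $P_{j,e}(\Psi)=\pi d_je^\perp\cdot(a_j-z_j)+p_{j,e}(t,\ba)$, with $|\partial_{\ba}p_{j,e}|\lesssim\ell^{-2}\log t$ and $|\partial_tp_{j,e}|\lesssim\ell^{-3}$.
\item[(iv)] $|(G,\partial_{\ba}\Psi)|\lesssim\ell^{-3}\log t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_j=U(r_j)$ and $D_{j,e}=e\cdot\partial_{a_j}+\xi_{j,e}\cdot\nabla$. On $B(z_k,\kappa\ell)$, any such operator $D$ annihilates the functions of $x-a_k$. There, the singular part of $B$ is
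\[
-2v_k\cdot\big[(v-v_k)(x)-(v-v_k)(a_k)\big].
\]
Using also $\sum d_jX_j=0$ at infinity, we obtain $|\nabla^kB|\lesssim(\ell+r)^{-2}r^{-k}$ and
\begin{equation}\label{D}
|DB|+|D\log A|\lesssim\ell^{-1}(\ell+r)^{-2},\qquad|Dv|\lesssim(\ell+r)^{-2},\qquad|D\Psi|\lesssim(\ell+r)^{-1}.
\end{equation}
This implies (i).

Proof of (ii). We have $G=(G_1+iG_2)\Psi$, where
\begin{equation}\label{G12}
G_1=-\frac{\Delta A}A+|v|^2-1+\rho-V\cdot v-\mu,\qquad G_2=(V-2v)\cdot\nabla\log A .
\end{equation}
The equation $\Delta U_j=(|v_j|^2-1+U_j^2)U_j$ gives
\begin{align*}
G_1={}&\Big[\prod U_j^2-1+\sum(1-U_j^2)\Big]+\Big[(2\eta+\eta^2)\prod U_j^2-B\Big]\\
&-\sum_{j\ne k}\nabla\log U_j\cdot\nabla\log U_k-\frac{\Delta\eta+2\nabla\eta\cdot\sum\nabla\log U_j}{1+\eta}.
\end{align*}
After multiplication by $A\lesssim r/\jr$, each term satisfies the claimed bound.

For $G_2$, we use $v_j\cdot\nabla U_j=0$ and $|V-2(v-v_j)|\lesssim\ell^{-2}r_j$ when $r_j\le\kappa\ell/2$. When $r_j\ge\kappa\ell/2$, we use $|V-2v|\lesssim1/r$ and $|\nabla\log U_j|\lesssim(\ell+r)^{-3}$. The term containing $\nabla\eta$ is bounded by $(\ell+r)^{-2}r^{-2}$ and vanishes for $r\leq1$.

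Next, $(\partial_X+V\cdot\nabla)\Psi=(\alpha-i\mu)\Psi$ with $\alpha=(\partial_X+V\cdot\nabla)\log A$, which gives the identity in (ii). The field $V-\sum\xi_{j,X_j}$ is $O(\ell^{-1})$ and supported in $\Sigma$. So the bound on $\alpha$ follows from \eqref{D} and (i).

Proof of (iii). Write $\xi=\xi_{j,e}$. Since $\operatorname{curl}v=2\pi\sum d_k\delta_{a_k}$, and since $v\otimes v-\frac12|v|^2\mathrm{Id}$ is divergence free away from the $a_k$, we have
\begin{equation}\label{res}
\frac12\int\xi\cdot v=\pi d_je^\perp\cdot(a_j-z_j),\qquad\int\nabla\xi:v\otimes v=\pi d_je^\perp\cdot X_j .
\end{equation}
The second identity is obtained by computing the flux through a small circle around $a_j$. Thus $p_{j,e}=\frac12\int(\rho-1)\xi\cdot v$. The field $\partial_t\xi$ is $O(\ell^{-2})$ and supported in $\Sigma$, which bounds $\partial_tp_{j,e}$. As the fields $\xi_{k,e'}$ are divergence free,
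\[
e'\cdot\partial_{a_k}p_{j,e}=\frac12\int D_{k,e'}\big((\rho-1)\xi\cdot v\big),
\]
which is $O(\ell^{-2}\log t)$ by \eqref{D}.

Proof of (iv). We have $e\cdot\partial_{a_j}\Psi=D_{j,e}\Psi-\xi\cdot\nabla\Psi$, and $|(G,D_{j,e}\Psi)|\lesssim\ell^{-3}\log t$ by (ii) and \eqref{D}. By (ii) again,
\[
(G,\xi\cdot\nabla\Psi)=\int\nabla\xi:\sT(\Psi)-\partial_XP_{j,e}(\Psi)+O(\ell^{-3}).
\]
By \eqref{res} and (iii), the integral and $\partial_XP_{j,e}(\Psi)$ both equal $\pi d_je^\perp\cdot X_j+O(\ell^{-3}\log t)$.
\end{proof}

\subsection{Modulation and bootstrap}
Decreasing $\delta$, we may assume that $\delta<\frac12$ and that the real linear map
\[
M=\mathrm DX(\bc)+\tfrac12-\delta-i\omega
\]
of $\R^{2n}$ has no eigenvalue on the imaginary axis. Let $\R^{2n}=E^+\oplus E^-$ be its spectral splitting according to the sign of the real part. Choose an inner product, with norm $|\cdot|_*$, and $\nu>0$ such that
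\begin{equation}\label{hyperb}
\pm(M\by^\pm,\by^\pm)_*\ge\nu|\by^\pm|_*^2\quad\text{for }\by^\pm\in E^\pm .
\end{equation}
Since $\sum d_j(M\by)_j=(\frac12-\delta-i\omega)\sum d_jy_j$, we have $\sum d_jy_j=0$ on $E^-$.

Let $T>T_0$, and let $\by_T\in E^-$ with $|\by_T|_*\le1$. We consider the solution $\psi$ of \eqref{GP} with
\begin{equation}\label{data}
\psi(T)=\Psi_{\ba_T},\qquad\ba_T=\bz(T)+T^{-1/2+\delta}e^{i\vartheta(T)}\by_T .
\end{equation}
The configurations $\ba_T$ and $\bz(T)$ have the same moment $\sum d_ja_j$. Hence $\Psi_{\ba_T}-\Psi_{\bz(T)}$ is $O(|x|^{-2})$, together with its derivatives. By Appendix~\ref{app}, $\psi-\Psi_{\bz(T)}\in C(\R;H^2)\cap C^1(\R;L^2)$, and this function depends continuously on $\by_T$ in $H^1$, locally uniformly in time.

By Lemma~\ref{prof}(iii), the map $\ba\mapsto(P_{j,e}(\Psi_{\ba}))_{j,e}$ is a small $C^1$ perturbation of an affine isomorphism on the ball $|\ba-\bz(t)|<1$. So the conditions
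\begin{equation}\label{orth}
P_{j,e}(\psi(t))=P_{j,e}(\Psi_{\ba(t)})\quad\text{for all }j,e
\end{equation}
define a $C^1$ curve with $\ba(T)=\ba_T$, as long as it stays in this ball. From now on $\Psi$, $V$, $\mu$ and the related functions are evaluated at $\ba(t)$. Set
\begin{gather*}
\ep=\psi-\Psi,\qquad\zeta=\ep/\Psi,\qquad\sigma=|\psi|^2-\rho,\qquad\by=t^{1/2-\delta}e^{-i\vartheta}(\ba-\bz),\\
\cN=\|\nabla\zeta\|_{L^2(r\ge1)}+\|\sigma\|_{L^2}+\|\ep\|_{H^1_\ul}.
\end{gather*}
At each time, $\ep$ is the sum of an $H^2$ function and a smooth function which is $O(|x|^{-1})$ with gradient $O(|x|^{-2})$. This justifies the integrations by parts below. The function $\cN$ is continuous and $\cN(T)=0$.

The bootstrap estimates are
\begin{equation}\label{boot}
\cN\le N,\qquad|\by^+|_*\le1,\qquad|\by^-|_*\le1 .
\end{equation}
Let $T_\star\in[T_0,T]$ be the smallest time such that $\ba$ is defined and \eqref{boot} holds on $[T_\star,T]$.

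\begin{proposition}\label{prop}
If $T_0$ is large enough, then for each $T>T_0$ there is $\by_T$ such that $T_\star=T_0$.
\end{proposition}

Until the end of its proof we work on $[T_\star,T]$, and we use the following consequences of \eqref{boot} without further mention. If $w>0$ is a weight whose values on any unit disc are comparable, the Sobolev inequality on unit discs gives
\[
\big\|w|\ep|^k\big\|_{L^p}\lesssim N^k\|w\|_{L^p},\qquad1\le k,p<\infty .
\]
For $r\ge1$, we have $|\nabla\ep|\lesssim|\nabla\zeta|+|\ep|/r$ and $2\rho\zeta_1=\sigma-|\ep|^2$. In particular,
\[
\|\zeta\|_{L^2(\Sigma)}\lesssim\ell N,\qquad\|\zeta^2\|_{L^2(\Sigma)}\lesssim\ell N^2,\qquad\|\zeta_1\|_{L^2(\Sigma)}+\|\nabla\ep\|_{L^2(\Sigma)}\lesssim N .
\]

\begin{lemma}\label{mod}
We have $|\dot\ba-X(\ba)|\lesssim N/\ell$. The error $F=i\partial_t\Psi-E'(\Psi)$ satisfies
\begin{equation}\label{F}
|F|\lesssim\ell^{-2}\jr^{-2}+\ell^{-1}N\jr^{-1},\qquad|\im(F/\Psi)|\lesssim\ell^{-4}\ \text{ on }\Sigma,\qquad|(G,iF)|\lesssim\ell^{-4}N\log t .
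\end{equation}
\end{lemma}
\begin{proof}
Let $\xi=\xi_{j,e}$. We have $\|J(\psi)-v\|_{L^1(\Sigma)}\lesssim\ell N$ and $\|\sT(\psi)-v\otimes v\|_{L^1(\Sigma)}\lesssim N$. Thus, by \eqref{laws} and \eqref{res},
\[
\frac d{dt}P_{j,e}(\psi)=\frac12\int\partial_t\xi\cdot J(\psi)+\int\nabla\xi:\sT(\psi)=\pi d_je^\perp\cdot(X_j-\dot z_j)+O(N/\ell).
\]
By \eqref{orth} and Lemma~\ref{prof}(iii), the same quantity equals $\pi d_je^\perp\cdot(\dot a_j-\dot z_j)+O(\ell^{-3}+\ell^{-2}|\dot\ba|\log t)$. The first claim follows. Then \eqref{F} is a consequence of Lemma~\ref{prof}, of $(G,iG)=0$, and of the formula
\[
F=-G+i\alpha\Psi+i(\dot\ba-X)\cdot\partial_{\ba}\Psi.\qedhere
\]
\end{proof}

We introduce the linearized phase $\theta$ and the relative momentum $\Pi$:
\[
\theta=\im(\bar\Psi\ep)=\rho\zeta_2,\qquad\Pi=J(\psi)-J(\Psi)-\nabla\theta=2\im(\bar\ep\nabla\Psi)+J(\ep).
\]
For $r\ge1$,
\begin{equation}\label{Pi}
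\Pi=\sigma v-\zeta_2\nabla\rho+\rho J(\zeta),\qquad J(\zeta)=2\zeta_1\nabla\zeta_2-\nabla(\zeta_1\zeta_2).
\end{equation}
The equations of $\psi$ and $\Psi$ give
\begin{equation}\label{theta}
\partial_t\theta=\dv K-\sigma\la\Psi,\psi\ra+\la F,\psi\ra,\qquad K=\la\Psi,\nabla\ep\ra-\la\ep,\nabla\Psi\ra=\rho\nabla\zeta_1-2\theta v .
\end{equation}

\subsection{Energy estimates}
The main functional is
\[
\cI=\lim_{L\to\infty}\int\chi(x/L)\big(e(\psi)-e(\Psi)\big)-\frac12\int(V\cdot\Pi+\mu\sigma).
\]
It needs two corrections. Let $\partial^\flat=\partial_t+\partial_X$ act on functions of $(t,\ba,x)$, and set
\[
Y=\tfrac12\partial^\flat V+\nabla\mu+(\nabla V+\nabla V^T)v,\qquad Z=\tfrac12\partial^\flat\mu+\chi_0Y\cdot v-\nabla V:v\otimes v .
\]
Near $a_j$ we have $V=X_j$ and $\mu=\sum_{k\ne j}(X_k-X_j)\cdot v_k$. Since $\nabla v_k$ is symmetric and $\frac12\partial_XX_j=\sum_{k\ne j}((X_j-X_k)\cdot\nabla)v_k(a_j)$, we find $Y(a_j)=0$. With \eqref{symb}, this gives
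\begin{gather}
|Y|\lesssim\jr(\ell+r)^{-4},\qquad|\nabla Y|\lesssim(\ell+r)^{-4},\label{Y}\\
|Z|+\jr|\nabla Z|\lesssim\ell^{-2}(\ell+r)^{-2},\qquad\Big|\frac{dZ}{dt}\Big|\lesssim\ell^{-3}(\ell+r)^{-2}\big(\ell^{-1}+\jr^{-1}\big).\label{Z}
\end{gather}
Writing $\hat f=m_R*f$, we define
\[
\cL=\int\chi(x/t)Z\theta,\qquad\cJ=\frac12\int q\,\hat\zeta_1\hat\zeta_2,\qquad\cH=\cI-\cL+\cJ .
\]
Note that $\cH(T)=0$. Let
\[
\Omega=\{r>R\},\qquad\cE=\int_\Omega\Big(\frac12|\nabla\zeta|^2+\frac14\sigma^2\Big).
\]

\begin{lemma}\label{dyn}
We have $\cH'\ge-\dfrac3{2t}\cE-Ct^{-3}\log^5t$.
\end{lemma}
\begin{proof}
We write $\approx$ for equality up to $O(\ell^{-4}N\log t)=O(t^{-3}\log^5t)$. Terms of size $R\ell^{-3}N^2$, $\ell^{-1}N^3$ or $\ell^{-2}N^2/R$ are negligible in this sense.

\emph{Step 1.} We claim that
\begin{equation}\label{dI}
\cI'\approx-\int\nabla V:\sT(\zeta)+\frac14\int\zeta_2^2\Delta q-\int Z\sigma .
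\end{equation}
Let $\delta J=J(\psi)-J(\Psi)$ and $\delta\sT=\sT(\psi)-\sT(\Psi)$, and note that $\int V\cdot\Pi=\int(V\cdot\delta J+q\theta)$. We use the conservation of the renormalized energy, \eqref{laws}, \eqref{theta} and $\partial_t\Psi=-iE'(\Psi)-iF$. With a dot denoting the total time derivative, this gives
\begin{equation}\label{exact}
\begin{aligned}
-\cI'={}&\frac12\int(\dot V\cdot\Pi+\dot\mu\sigma)+\int\nabla\mu\cdot\delta J+\int\nabla V:\delta\sT\\
&+\frac14\int q\big(2\rho\sigma+\sigma^2-2\sigma\la\Psi,\psi\ra\big)-\frac14\int\sigma\Delta q-\frac12\int\nabla q\cdot K\\
&-(G,iF)+\frac12\int q\la F,\ep\ra .
\end{aligned}
\end{equation}
The last line is negligible by \eqref{F}. Indeed, on $\Sigma$ we have $|\la F,\ep\ra|\lesssim\ell^{-2}N|\zeta_1|+\ell^{-4}|\zeta_2|$.

Since $\la\Psi,\psi\ra=\rho+\frac12\sigma-\frac12|\ep|^2$, the first term on the second line equals $\frac14\int q\sigma|\ep|^2=O(\ell^{-1}N^3)$. Integrating by parts and using $2\rho\zeta_1=\sigma-|\ep|^2$, we get
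\[
-\frac14\int\sigma\Delta q-\frac12\int\nabla q\cdot K\approx-\frac14\int\zeta_2^2\Delta q-\int qv\cdot(\delta J-\Pi).
\]
On $\Sigma$, with $s=\sigma/\rho$,
\[
\delta\sT=\rho\sT(\zeta)+v\otimes\delta J+\delta J\otimes v-\sigma v\otimes v+s\nabla A\otimes\nabla A+\tfrac A2(\nabla A\otimes\nabla s+\nabla s\otimes\nabla A).
\]
After an integration by parts, the terms containing $\nabla A$ contribute $O(\ell^{-5}N)$ to \eqref{exact}. We may also replace $\rho\sT(\zeta)$ by $\sT(\zeta)$. The total coefficient of $\delta J$ in \eqref{exact} is therefore
\[
Y_0=\nabla\mu+(\nabla V+\nabla V^T)v-qv .
\]
This smooth field is divergence free. Near $a_j$ this holds because $\mu$ is harmonic. Elsewhere, $\nabla v$ is symmetric and traceless, so that
\[
-\Delta\mu=\Delta(V\cdot v)=\Delta V\cdot v+2\nabla V:\nabla v=\dv\big[(\nabla V+\nabla V^T)v-qv\big].
\]
Hence $\int Y_0\cdot\delta J=\int Y_0\cdot\Pi$. Setting $\tilde Y=Y+\frac12(\dot\ba-X)\cdot\partial_{\ba}V$, we arrive at
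\[
-\cI'\approx\int\nabla V:\sT(\zeta)-\frac14\int\zeta_2^2\Delta q+\int\tilde Y\cdot\Pi+\int\Big(\frac{\dot\mu}2-\nabla V:v\otimes v\Big)\sigma .
\]

By Lemma~\ref{mod}, $\tilde Y$ also satisfies \eqref{Y}. The integral of $(1-\chi_0)\tilde Y\cdot\Pi$ is $O(\ell^{-4}N)$. For the rest we use \eqref{Pi} and the bounds
\begin{gather*}
\int\chi_0|\tilde Y||\nabla\rho||\zeta_2|\lesssim\ell^{-4}N\log t,\\
\int\chi_0|\tilde Y||\zeta_1||\nabla\zeta_2|+\int|\dv(\chi_0\rho\tilde Y)||\zeta_1\zeta_2|\lesssim\ell^{-3}N^2+\ell^{-2}N^3 .
\end{gather*}
Thus $\int\tilde Y\cdot\Pi\approx\int\chi_0\tilde Y\cdot v\,\sigma$. Finally, replacing $\tilde Y$ by $Y$ and $\dot\mu$ by $\partial^\flat\mu$ costs $O(\ell^{-3}N^2\sqrt{\log t})$, by \eqref{symb} and Lemma~\ref{mod}. This proves \eqref{dI}.

\emph{Step 2.} We claim that $\cL'\approx-\int Z\sigma$. Let $\tilde Z=\chi(x/t)Z$. By \eqref{theta},
\[
\cL'+\int Z\sigma=\int\dot{\tilde Z}\theta-\int\nabla\tilde Z\cdot K+\int(Z-\tilde Z)\sigma+\int\tilde Z\sigma\big(1-\la\Psi,\psi\ra\big)+\int\tilde Z\la F,\psi\ra .
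\]
By \eqref{Z}, each of
\[
\|\dot{\tilde Z}\|_{L^1},\quad\|\nabla\tilde Z\|_{L^2},\quad\|\jr^{-1}\nabla\tilde Z\|_{L^1},\quad\|Z-\tilde Z\|_{L^2},\quad\|\jr^{-2}Z\|_{L^2}
\]
is $O(\ell^{-4}\log t)$, and $\|Z\|_{L^2}\lesssim\ell^{-3}$. Since $|1-\la\Psi,\psi\ra|\lesssim\jr^{-2}+|\ep|$, the first four terms are negligible. So is the last one, by \eqref{Z} and \eqref{F}.

\emph{Step 3.} We claim that
\begin{equation}\label{dJ}
\cJ'\approx\frac12\int q|\nabla\hat\zeta_2|^2-\frac14\int q\hat\sigma^2-\frac14\int\zeta_2^2\Delta q .
\end{equation}
On $\Sigma$,
\[
\partial_t\zeta=i\Delta\zeta+2i(\nabla\log A+iv)\cdot\nabla\zeta+i(F/\Psi-\sigma)(1+\zeta).
\]
We write this as
\[
\partial_t\zeta_1=-\Delta\zeta_2-2\dv(\zeta_1v)+f_1,\qquad\partial_t\zeta_2=\Delta\zeta_1-\sigma+f_2 .
\]
By \eqref{F}, $\|f_1\|_{L^1(\Sigma)}\lesssim\ell^{-2}$. Also, $f_2=-\sigma\zeta_1+O_{L^2(\Sigma)}(N/\ell)$. On the support of $q$,
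\[
\|\hat\zeta\|_{L^\infty}+\|\hat\zeta_1\|_{L^2}+R^2\|\Delta\hat\zeta_1\|_{L^2}\lesssim N,\qquad\|\hat f_2\|_{L^2}\lesssim N/\ell .
\]
Moreover, $\|\nabla(q\hat\zeta_2)\|_{L^2}\lesssim\ell^{-2}N$ and $\|\zeta_1v\|_{L^2(\Sigma)}\lesssim N/\ell$. Hence the contributions of $f_1$, $f_2$, $\Delta\zeta_1$ and $\dv(\zeta_1v)$ to $\cJ'$ are negligible. The time derivatives of $q$ and $m_R$ contribute $O(\ell^{-3}N^2)$. We are left with
\[
\cJ'\approx-\frac12\int q\hat\zeta_2\Delta\hat\zeta_2-\frac12\int q\hat\zeta_1\hat\sigma=\frac12\int q|\nabla\hat\zeta_2|^2-\frac14\int\hat\zeta_2^2\Delta q-\frac12\int q\hat\zeta_1\hat\sigma .
\]
On the support of $q$ we have $\|\hat\zeta_2-\zeta_2\|_{L^2}\lesssim RN$ and $\|\hat\zeta_1-\frac12\hat\sigma\|_{L^2}\lesssim\ell N^2$. This gives \eqref{dJ}.

\emph{Step 4.} Adding the three formulas,
\[
\cH'\approx-\int\nabla V:\sT(\zeta)+\frac12\int q|\nabla\hat\zeta_2|^2-\frac14\int q\hat\sigma^2 .
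\]
The matrix $\sT(\zeta)$ is nonnegative, with trace $|\nabla\zeta|^2$. By \eqref{conf}, $-\frac1{4t}\le q\le\frac5{4t}$. Convolution with $m_R$ does not increase $L^2$ norms, so the right-hand side is at least
\[
-\frac1t\int_\Sigma\Big(\frac58|\nabla\zeta|^2+\frac18|\nabla\zeta|^2+\frac5{16}\sigma^2\Big)\ge-\frac3{2t}\cE.\qedhere
\]
\end{proof}

On $B_R$, define $g_j=W\,\zeta(a_j+\cdot)$ if $d_j=1$, and $g_j=W\,\bar\zeta(a_j+\cdot)$ if $d_j=-1$. Up to complex conjugation, $\ep(a_j+\cdot)$ is the product of $g_j$ and a factor of modulus $1+O(\ell^{-2})$ and gradient $O(\ell^{-1})$. In particular $g_j\in H^1(B_R)$. Let $b_j$, $\gamma_j$, $g_j^\perp$ be given by \eqref{dec}.

\begin{lemma}\label{stat}
We have $\cH\ge\cE+\frac c2\sum_j\|g_j^\perp\|_{(R)}^2-Ct^{-2}\log^5t$.
\end{lemma}
\begin{proof}
In this proof, negligible means $O(\ell^{-2}N\log t)=O(t^{-2}\log^5t)$. This includes $N^2/R$, as well as $N^2/\ell$ and $N^3$ multiplied by any power of $R$. By \eqref{Z}, $\cL$ is negligible, and so is $\cJ=O(N^2/\ell)$.

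Expanding the energy, we have $\cI=(G,\ep)+\int\mathfrak h$, where
\[
\mathfrak h=\tfrac12|\nabla\ep|^2-\tfrac12(1-\rho+\mu)|\ep|^2-\tfrac12V\cdot J(\ep)+\tfrac14\sigma^2 .
\]
The term $(G,\ep)$ is negligible by Lemma~\ref{prof}(ii). On $\Omega$, by \eqref{G12},
\[
\mathfrak h=\tfrac12\rho|\nabla\zeta|^2+\tfrac14\sigma^2+\tfrac12G_1|\ep|^2+\tfrac12\dv\big(|\zeta|^2A\nabla A\big)+\rho(v-\tfrac12V)\cdot J(\zeta).
\]
The first three terms give $\cE$, up to a negligible error. The fourth produces boundary terms on the circles $r_j=R$. Adding them to the integrals of $\mathfrak h$ over the discs $B(a_j,R)$, we obtain
\[
\frac12\sum_jQ_R(g_j)+O\big(R^C(N^2/\ell+N^3)\big).
\]
By Lemma~\ref{coer} and $|b_j|\lesssim N$, it remains to prove that the integral over $\Omega$ of the last term is negligible.

Let $\Theta\in C_c^\infty(\mathbb C)$ be equal to $\arg(1+\zeta)$ for $|\zeta|\le\frac12$, and let $k=\Theta(\zeta)-\zeta_2$. Then
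\[
|k|\lesssim\min\big(|\zeta|^2,\,|\zeta_1\zeta_2|+|\zeta|^3\big),\qquad|J(\zeta)-\nabla k|\lesssim\big(|\sigma|+\mathbf 1_{|\zeta|>1/2}\big)|\nabla\zeta| .
\]
The mean of $\zeta$ on each unit square meeting $\Omega$ is $O(N)$. By the Poincar\'e and Chebyshev inequalities on these squares, the set $\Omega\cap\{|\zeta|>\frac12\}$ has measure $O(N^2)$. Thus $\|J(\zeta)-\nabla k\|_{L^1(\Omega)}\lesssim N^2$. Since $|v-\frac12V|\lesssim1/R$ on $\Omega$, we may replace $J(\zeta)$ by $\nabla k$.

We now integrate by parts. On $\partial\Omega$, the normal component of $v-\frac12V$ is $O(\ell^{-1})$, because $v_j$ is tangent to the circle $r_j=R$. In $\Omega$, we have $\dv(\rho(v-\frac12V))=-\rho G_2-\frac12\rho q$. Therefore
\[
\Big|\int_\Omega\rho(v-\tfrac12V)\cdot\nabla k\Big|\lesssim\frac{RN^2}\ell+\int_\Omega|G||\zeta|^2+\ell^{-2}\int_\Sigma\big(|\zeta_1\zeta_2|+|\zeta|^3\big),
\]
which is negligible.
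\end{proof}

\subsection{Control of the remainder}
\begin{lemma}\label{impr}
On $[T_\star,T]$, we have $\cN\lesssim t^{-1}\log^{7/2}t$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{dyn} and~\ref{stat}, $(t^{3/2}\cH)'\ge-Ct^{-3/2}\log^5t$. Integrating on $[t,T]$ and using $\cH(T)=0$, we get $\cH\le Ct^{-2}\log^5t$. By Lemma~\ref{stat},
\begin{equation}\label{N1}
\cE^{1/2}+\sum_j\|g_j^\perp\|_{(R)}\lesssim t^{-1}\log^{5/2}t .
\end{equation}
It remains to control the translations and the phase. Let $N_1=t^{-1}\log^3t$.

\emph{Translations.} Condition \eqref{orth} means that $\int\xi_{j,e}\cdot\Pi=0$. By \eqref{Pi} and \eqref{N1}, the part of this integral over $\Omega$ is
\[
O\big(\sqrt{\log t}\,\cE^{1/2}+N/R+\ell N^2\big)=O(N_1).
\]
The part over $B(a_j,R)$ equals $2d_j\int_{B_R}\im(\bar g_j\,e\cdot\nabla W)+O(R^CN/\ell)$. We insert \eqref{dec} in the last integral. The term $i\gamma_jW$ contributes $0$, by parity. The term $g_j^\perp$ contributes $O(\sqrt{\log R}\,\|g_j^\perp\|_{(R)})$, since $\im(\overline{W\zeta}\,\nabla W)=U^2\zeta_1x^\perp/|x|^2-\zeta_2U\nabla U$. The term $b_j\cdot\nabla W$ contributes
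\[
(b_j^\perp\cdot e)\int_{B_R}\det\nabla W=\pi U(R)^2\,b_j^\perp\cdot e .
\]
Hence $|b_j|\lesssim N_1$. The coefficient $\gamma_j$ enters neither $\nabla\zeta$ nor $\zeta_1$. Since $\sigma=2\rho\zeta_1+|\ep|^2$, we deduce that
\begin{equation}\label{N2}
\|\nabla\zeta\|_{L^2(r\ge1)}+\|\sigma\|_{L^2}\lesssim N_1 .
\end{equation}

\emph{Phase.} Fix $x_0\in\R^2$, and let $L=t^2$ and $\Gamma(t)=\int m_L(x-x_0)\theta$. Then $\Gamma(T)=0$ and
\[
\Gamma'=\frac2t\int m_L(x-x_0)\,(x-x_0)\cdot\nabla\theta+\int m_L(x-x_0)\,\partial_t\theta .
\]
By \eqref{N2}, $\nabla\theta=O_{L^2}(N_1)+O_{L^1}(N)$, so the first term is $O(N_1/t)$. The second is $O(N/L)$ by \eqref{theta} and \eqref{F}. Hence $|\Gamma|\lesssim N_1$, uniformly in $x_0$.

Extend $\zeta_2$ from $\{r\ge1\}$ to a function $u$ on $\R^2$ with $\|\nabla u\|_{L^2}\lesssim N_1$ and $\|u\|_{L^2(r\le1)}\lesssim N$. Since $|\theta-u|\lesssim\jr^{-2}(|u|+|\ep|)$, we have $|m_L*u(x_0)|\lesssim N_1$. Moreover, $m_1-m_L$ is the divergence of a field which is bounded by $C(1+|x|)^{-1}$ and supported in $B_{2L}$. Therefore
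\[
\|u\|_{L^2(B(x_0,1))}\lesssim|m_L*u(x_0)|+\sqrt{\log L}\,\|\nabla u\|_{L^2}\lesssim t^{-1}\log^{7/2}t .
\]
By \eqref{N2} and $2\rho\zeta_1=\sigma-|\ep|^2$, the same bound holds for $\zeta_1$ on $B(x_0,1)\cap\{r\ge1\}$. It then holds for $\gamma_j$, by \eqref{dec} on the annulus $1<|x|<2$. With \eqref{N1} and \eqref{N2}, this gives $\|\ep\|_{H^1_\ul}\lesssim t^{-1}\log^{7/2}t$.
\end{proof}

\subsection{Closing the bootstrap argument}
\begin{proof}[Proof of Proposition~\ref{prop}]
For $T_0$ large, Lemma~\ref{impr} gives $\cN\le N/2$ on $[T_\star,T]$. By Lemma~\ref{mod},
\[
\frac d{dt}(\ba-\bz)=\mathrm DX(\bz)(\ba-\bz)+O\big(\ell^{-3}|\ba-\bz|^2+N/\ell\big).
\]
By Lemma~\ref{ode}, this implies $t\dot\by=M\by+o(1)$ as $t\to\infty$, uniformly in $T$ and $\by_T$. So, by \eqref{hyperb} and for $T_0$ large,
\begin{equation}\label{trans}
\pm\frac d{dt}|\by^\pm|_*^2>0\quad\text{at any time of $[T_\star,T]$ where }|\by^\pm|_*=1 .
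\end{equation}
Since $\by^+(T)=0$, it follows that $|\by^+|_*<1$ on $[T_\star,T]$. Thus $T_\star>T_0$ implies $|\by^-(T_\star)|_*=1$. If $E^-=\{0\}$, the proof is complete.

Otherwise, suppose that $T_\star>T_0$ for every $\by_T$ in the closed unit ball of $E^-$. By \eqref{trans}, $T_\star$ is the only time of $[T_\star,T]$ at which $|\by^-|_*=1$, and the crossing is transversal. Hence $T_\star$ depends continuously on $\by_T$, and $T_\star=T$ when $|\by_T|_*=1$. The map $\by_T\mapsto\by^-(T_\star)$ is then a continuous retraction of the ball onto its boundary, contradicting Brouwer's theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{main} from Proposition~\ref{prop}}
Let $\psi_T$ be the solution given by Proposition~\ref{prop}, with modulation curve $\ba=\ba^T$. On $[T_0,T]$ we have $|\ba-\bz|\lesssim t^{-1/2+\delta}$ and $\|\psi_T-W_{\ba}\|_{H^1_\ul}\lesssim N$. Moreover, $\|W_{\ba}-W_{\bz}\|_{W^{1,\infty}}\lesssim|\ba-\bz|$ and
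\[
\big|\nabla\big((\Psi-W_{\bz})\overline{W_{\bz}}\big)\big|+\big|\rho-|W_{\bz}|^2\big|\lesssim|\ba-\bz|\jr^{-2}+(\ell+r)^{-2}.
\]
For $r\geq3$ we also have $|\nabla(\ep\overline{W_{\bz}})|\lesssim|\nabla\zeta|+r^{-2}|\ep|$. Hence $\psi_T$ satisfies \eqref{concl} on $[T_0,T]$, with a constant independent of $T$.

The functions $\psi_T$ are bounded in $H^1_{\rm loc}$, their time derivatives are bounded in $H^{-1}_{\rm loc}$, and the curves $\ba^T$ are uniformly Lipschitz. Along a sequence $T\to\infty$, the curves $\ba^T$ converge locally uniformly, and $\psi_T\to\psi$ in $L^4_{\rm loc}(\R^2)$ locally uniformly in $t\ge T_0$. The limit solves \eqref{GP} in the sense of distributions. By weak lower semicontinuity, it satisfies all the estimates of Theorem~\ref{main}. By Lemma~\ref{class} below, it is the restriction to $[T_0,\infty)$ of a global solution.\qed

\appendix
\section{The Cauchy problem}\label{app}
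Let $\mathcal V$ be the set of maps $U_0\in L^\infty(\R^2;\mathbb C)$ such that $\nabla|U_0|$, $1-|U_0|^2$ and all $\nabla^kU_0$, $k\ge2$, belong to $L^2$. It contains the profiles $\Psi_{\ba}$.

Bethuel and Smets \cite{BS} prove that, for $U_0\in\mathcal V$ and any datum in $U_0+H^1$, equation \eqref{GP} has a unique solution in $U_0+C(\R;H^1)$. They also prove that the renormalized energy $\lim_{L\to\infty}\int\chi(x/L)(e(\psi)-e(U_0))$ is conserved. The difference $\psi-U_0$ solves a Schr\"odinger equation with a cubic polynomial nonlinearity, smooth bounded coefficients and a source in $H^2$. The usual Strichartz estimates (see \cite[Chapters 4 and 5]{Ca}) therefore give continuous dependence in $H^1$, persistence of $H^2$ regularity, and uniqueness in the larger class $U_0+L^\infty_{\rm loc}(H^1)$.

\begin{lemma}\label{class}
Let $\psi$ be a distributional solution of \eqref{GP} on $[T_0,\infty)$, continuous in time with values in $L^4_{\rm loc}$, such that $\dist(\psi(t),W_{\bz(t)})$ is locally bounded. Then there is $U_0\in\mathcal V$ such that $\psi$ is the restriction of a solution in $U_0+C(\R;H^1)$.
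\end{lemma}
\begin{proof}
Let $\tilde v=\chi_0v$, computed at $\ba=\bz(t)$. Locally uniformly in time, $\psi$ is bounded in $H^1_\ul$, while $1-|\psi|^2$ and $\nabla\psi-i\tilde v\psi$ are bounded in $L^2$. It follows that $\nabla(\tilde v\psi)$ is bounded in $L^2$, and $\nabla^2\psi$ is bounded in $H^{-1}$. By the Sobolev inequality on unit discs, $(1-|\psi|^2)\psi$ is bounded in $H^{-1}$, and hence so is $\partial_t\psi$. Thus $f=\psi(t)-\psi(T_0)$ and $\Delta f$ are locally bounded in time with values in $H^{-1}$, which means that $f\in L^\infty_{\rm loc}(H^1)$.

Let $U_0=m*\psi(T_0)$. Since $m$ is radial, $\psi(T_0)-U_0$ is the convolution of $\Delta\psi(T_0)$ with a compactly supported kernel whose Fourier transform is $O((1+|\xi|)^{-2})$. So $\psi(T_0)-U_0\in H^1$. It follows that $1-|U_0|^2\in L^2$ and that $|\nabla|U_0||\le|\nabla U_0-i\tilde vU_0|\in L^2$. Moreover, $U_0$ is bounded and $\nabla^kU_0\in L^2$ for $k\ge2$. Hence $U_0\in\mathcal V$, and we conclude by uniqueness in $U_0+L^\infty_{\rm loc}(H^1)$.
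\end{proof}

\end{document}
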